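\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\title{The isomorphism problem for tubular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A group is tubular if it splits as a finite graph of groups with vertex groups $\Z^2$ and edge groups $\Z$. We prove that the isomorphism problem for tubular groups is undecidable, and that it is as hard as the isomorphism problem for all finitely presented groups. Our examples have one vertex and two mobile edges. With fewer mobile edges, we show that the problem is decidable.
\end{abstract}

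\section{Introduction}

Splittings over cyclic groups are at the heart of the solutions to the isomorphism problem given by Sela \cite{Sela} and Dahmani and Guirardel \cite{DaGu} for hyperbolic groups, and by Dahmani and Groves \cite{DaGr} for toral relatively hyperbolic groups. These solutions rely on acylindricity. Without it, a group may have infinitely many essentially different cyclic splittings, even when the vertex groups are as simple as possible.

In this paper we consider \textit{tubular groups}, that is, fundamental groups of finite graphs of groups with vertex groups $\Z^2$ and edge groups $\Z$. They are the fundamental groups of the aspherical complexes obtained by gluing annuli to tori along essential curves. The class contains Gersten's free-by-cyclic group which is not CAT(0) \cite{Ger}, Wise's non-Hopfian CAT(0) group \cite{Wise}, and the groups of Brady and Bridson with non-integral isoperimetric exponents \cite{BrBr}. Cashen gave an algorithm for their quasi-isometry problem \cite{Cash}, and Tao studied commensurability for graphs with one vertex and one loop \cite{Tao}. We show that there is no effective classification up to isomorphism.

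\begin{theorem}\label{main}
There exist a tubular group $K$ with a single vertex, and two elements $a,b$ of its vertex group, such that the tubular groups
$$G_r=\langle K,s\mid sbs^{-1}=a^r\rangle,\qquad r\geq 1,$$
have the following property. From a finite presentation $P$ one can compute an integer $r(P)$, in such a way that $G_{r(P)}\simeq G_{r(P')}$ if and only if $P$ and $P'$ present isomorphic groups.
\end{theorem}

\begin{corollary}\label{undec}
The isomorphism problem for tubular groups is undecidable. It remains undecidable for graphs with a single vertex, when one of the two groups is fixed and only one exponent varies in the presentation of the other.
\end{corollary}

For graphs of free abelian groups with edge groups of large rank, undecidability is due to Levitt \cite{Lev}. In that setting a group of matrices acts on the vertex group, and one may use the subgroups of $GL_4(\Z)$ with undecidable orbit problem found by Bogopolski, Martino and Ventura \cite{BMV}. With cyclic edge groups there is no such action, since a loop of the graph only multiplies an exponent by a rational number. We show that the orbits of any finitely generated group of integer matrices nevertheless appear, in the prime factorization of the exponent $r$.

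\begin{theorem}\label{orbits}
Let $\Lambda$ be a finitely generated subgroup of $GL_n(\Z)$. There exist $K$, $a$, $b$ as above, and a computable map $r:\Z^n\to\N$, such that $G_{r(u)}\simeq G_{r(u')}$ if and only if $u$ and $u'$ are in the same $\Lambda$-orbit.
\end{theorem}

Here is the idea. One edge of $K$ conjugates $a$ to a power $a^w$. When every prime factor of $r$ divides $w$, this edge may be traded for an edge conjugating $b$ to $b^w$. This is an instance of the connection move of Ascari, Casals-Ruiz and Kazachkov \cite{ACK}. The other edges allow us to rewrite $w$ and $r$ using new primes, with one set of rules for the powers of $a$ and another for the powers of $b$. Once $w$ has been rewritten, the edge cannot be traded back until $r$ has been rewritten \textit{completely}. A round trip therefore applies a prescribed matrix to the exponents of the primes in $r$.

Following Clay and Forester \cite{CF08}, call an edge \textit{mobile} if its group is conjugate to a proper subgroup of itself. The groups of Theorem \ref{main} have exactly two mobile edges, and this is optimal. In the next statement, the \textit{standard graph} is a normalization of the given graph of groups, described in Section \ref{prelim}.

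\begin{theorem}\label{dec}
There is an algorithm which decides whether two tubular groups are isomorphic, provided that one of them is given by a standard graph with at most one mobile edge. This applies in particular when one of them contains no Baumslag-Solitar group $BS(1,n)$ with $|n|\geq2$. The same holds if the vertex groups are allowed to be free abelian of any finite rank at least $2$.
\end{theorem}

The corresponding statements for graphs of infinite cyclic groups are due to Forester \cite{For06} when there is no non-trivial integral modulus, and to Dudkin \cite{Dud} when there is one mobile edge. Our proof of Theorem \ref{dec} follows the same strategy.

Theorem \ref{orbits} is proved in Section \ref{secorbits}, Theorem \ref{dec} in Section \ref{secdec}, and Theorem \ref{main} in the last section.

\section{Preliminaries}\label{prelim}

We only consider finite connected graphs of groups whose vertex groups are finitely generated free abelian and whose edge groups are infinite cyclic. Such a graph of groups is recorded by a \textit{labelled graph}. We choose a generator of each edge group, and we label each end of the edge with the image of this generator in the vertex group. An edge with labels $g$ and $g'$ is denoted by $(g,g')$. It is the same edge as $(g',g)$ or $(g^{-1},g'^{-1})$. An \textit{isomorphism} of labelled graphs is a graph isomorphism, together with isomorphisms of the vertex groups which preserve the labels up to these identifications.

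A vertex is \textit{cyclic} if its group is. A labelled graph is \textit{reduced} if every edge having a label that generates its vertex group is a loop. A subgroup is \textit{elliptic} if it fixes a point in the Bass-Serre tree. An edge which violates the condition of being reduced may be collapsed, without changing the fundamental group or the elliptic subgroups.

\paragraph{Moves}
The following operations do not change the fundamental group either.
\begin{itemize}
\item Let $f=(g,g')$ be an edge, and suppose that an end of another edge has label $g^n$, at the same vertex as $g$. The \textit{slide} of this end along $f$ moves it to the other endpoint of $f$, with label $g'^n$.
\item Let $\langle z\rangle$ be a cyclic vertex carrying a loop $(z,z^w)$, and let $\ell$ be a positive divisor of $w$. An \textit{induction} raises all the other labels at this vertex to the power $\ell$. The reverse operation is also called an induction.
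\item Let $(g,g^w)$ be a loop, and let $\ell\geq 2$ be a divisor of $w$. An \textit{$\mathcal A$-move} replaces this loop by a new cyclic vertex $\langle z\rangle$, a loop $(z,z^w)$ and an edge $(g,z^\ell)$. The reverse operation is an \textit{$\mathcal A^{-1}$-move}.
\end{itemize}

Two cocompact $G$-trees with the same elliptic subgroups are related by collapses and expansions \cite{For02}. If they are reduced, they are related by slides, inductions and $\mathcal A^{\pm1}$-moves through reduced trees \cite[Corollary 1.2]{CF09}. For our graphs of groups this reads as follows.

\begin{theorem}[Forester, Clay-Forester]\label{CF}
Let $\Gamma$ and $\Gamma'$ be reduced labelled graphs. Suppose that some isomorphism between their fundamental groups induces a bijection between the elliptic subgroups. Then a finite sequence of slides, inductions and $\mathcal A^{\pm1}$-moves takes $\Gamma$ to a labelled graph isomorphic to $\Gamma'$, and all the intermediate graphs are reduced.
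\end{theorem}

Two moves never occur in such a sequence, and we shall ignore them from now on. Let $(z,z^w)$ be a loop at a cyclic vertex $\langle z\rangle$ of a reduced graph. First, no end of this loop slides along an edge leading to another vertex. Indeed, the end $z$ cannot do so because the graph is reduced, and sliding the end $z^w$ would give a graph which is not reduced. Second, an $\mathcal A$-move on this loop would give a graph which is not reduced.

\paragraph{Standard graphs}
Consider a labelled graph whose vertex groups all have rank at least $2$. If it has no edge, its fundamental group is abelian, and otherwise it is not. We assume that there is an edge.

Suppose that a vertex has rank $2$ and that all the labels at this vertex lie in one maximal cyclic subgroup $\langle z\rangle$. We then replace it by the cyclic vertex $\langle z\rangle$ and a loop $(z,z)$. After doing so at every such vertex, we collapse edges one at a time until the graph is reduced. We call the result a \textit{standard graph}. Note that every cyclic vertex $\langle z\rangle$ of a standard graph carries a loop $(z,z)$.

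\begin{lemma}\label{elliptic}
Let $G$ be the fundamental group of a standard graph. The vertex groups of this graph are elliptic in every $G$-tree with cyclic edge stabilizers. Consequently, Theorem \ref{CF} applies to any two standard graphs with isomorphic fundamental groups.
\end{lemma}

\begin{proof}
Let $T$ be a $G$-tree with cyclic edge stabilizers. The centralizer of a hyperbolic element acts on its axis by translations, with cyclic kernel. It is therefore polycyclic of Hirsch length at most $2$. In particular, vertex groups of rank at least $3$ are elliptic in $T$.

Let $c$ generate an edge group of the graph we started from. The centralizer of $c$ contains an amalgam $\Z^m*_{\langle c\rangle}\Z^n$ with $m,n\geq 2$. This amalgam maps onto a free product of two infinite groups, so it is not polycyclic. Hence $c$ is elliptic in $T$. A vertex group of rank $1$ or $2$ of the standard graph has a subgroup of finite index generated by one or two such elements, and it is abelian. So it is elliptic.
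\end{proof}

\paragraph{Mobile edges}
A non-trivial element $g$ is \textit{mobile} if it is conjugate to $g^n$ for some $n$ with $|n|\geq 2$. An edge is mobile exactly when its labels are. Non-trivial powers of a mobile element are mobile, so an edge which slides along a mobile edge is itself mobile. If $tgt^{-1}=g^n$ with $g$ of infinite order and $|n|\geq2$, then $\langle g,t\rangle\simeq BS(1,n)$. Thus there is no mobile edge if the group has no such subgroup.

\section{Tubular groups attached to a group of matrices}\label{secorbits}

\subsection{Construction}

In this section $\Lambda$ is a subgroup of $GL_d(\Z)$ generated by matrices $M_1,\dots,M_k$, and $M_0$ is the identity. We assume that every column of every $M_j$ has sum $1$. This assumption is removed at the end of the section. The standard basis of $\Z^d$ is $e_1,\dots,e_d$.

Choose distinct primes $c_j$ and $p_{j,i}$ greater than $3$, for $0\leq j\leq k$ and $1\leq i\leq d$. For $v\in\Z^d$, put
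$$p_j^v=\prod_{i=1}^d p_{j,i}^{v_i},\qquad w_j=c_j\prod_{i=1}^d p_{j,i},\qquad W=\{w_0,\dots,w_k\}.$$
For $w\in W$, a positive rational number is a \textit{$w$-unit} if it is a product of integral powers of prime factors of $w$. The $w_j$-units are exactly the numbers $w_j^np_j^v$ with $n\in\Z$ and $v\in\Z^d$.

Define two homomorphisms $\theta_x,\theta_y:\Q_{>0}\to\Z^d$ by
$$\theta_x(w_j^np_j^v)=v,\qquad \theta_y(w_j^np_j^v)=M_jv,$$
and by sending all other primes to $0$. The following observation is the reason for the construction:
\begin{equation}\label{unit}
\text{if $r$ is a $w$-unit for some $w\in W$, then $\theta_y(r)\in\Lambda\,\theta_x(r)$.}
\end{equation}

Fix an integer $N\geq 2$ larger than the absolute values of the entries of all the $M_j$. Consider the following two sets of pairs of integers, where $1\leq j\leq k$ and $1\leq i\leq d$:
\begin{align*}
R_x&=\{(w_j,w_0)\}\cup\{(w_0^Np_{j,i},\ w_0^Np_{0,i})\},\\
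R_y&=\{(w_j,w_0)\}\cup\{(w_0^Np_{j,i},\ w_0^Np_0^{M_je_i})\}.
\end{align*}
Let $\mathcal N$ be the multiplicative monoid of positive integers prime to $6$. We denote by $\equiv_x$ and $\equiv_y$ the congruences on $\mathcal N$ generated by $R_x$ and $R_y$.

\begin{lemma}\label{cong}
Let $*$ stand for $x$ or $y$.
\begin{enumerate}
\item If $m\equiv_*n$, then $\theta_*(m)=\theta_*(n)$, and $m$ and $n$ have the same number of prime factors counted with multiplicity.
\item The class of $w_0$ for $\equiv_*$ is $W$.
\item For every $v\in\Z^d$, every $j$ and every large enough $n$, we have
$$w_j^np_j^v\equiv_x w_0^np_0^v\qquad\text{and}\qquad w_j^np_j^v\equiv_y w_0^np_0^{M_jv}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first point holds for the generating pairs, because the columns of $M_j$ have sum $1$.

The entries of the pairs other than $(w_j,w_0)$ are divisible by $c_0^2$, so they divide no element of $W$. No element of $W$ divides another one. This gives the second point.

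For the third point, invert $w_0$ in the commutative monoid $\mathcal N/{\equiv_y}$. Since $w_j\equiv_yw_0$, all the chosen primes become invertible, and the relations give $p_{j,i}=p_0^{M_je_i}$. Take $n$ so large that $w_j^np_j^v$ and $w_0^np_0^{M_jv}$ are integers. These integers have the same image in the localized monoid. Hence they become congruent after multiplication by a power of $w_0$, and this amounts to increasing $n$. The argument for $\equiv_x$ is the same.
\end{proof}

Let $H$ be the tubular group with a single vertex $\langle x,y\rangle\simeq\Z^2$, a loop $(x^m,x^n)$ for each $(m,n)\in R_x$, and a loop $(y^m,y^n)$ for each $(m,n)\in R_y$. Put
$$a=x^2,\qquad b=y^3.$$
For $w,r\in\mathcal N$, define the tubular groups
\begin{align*}
G_x(w,r)&=\langle H,t,s\mid tat^{-1}=a^w,\ sbs^{-1}=a^r\rangle,\\
G_y(w,r)&=\langle H,\tau,\sigma\mid \tau b\tau^{-1}=b^w,\ \sigma a\sigma^{-1}=b^r\rangle.
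\end{align*}

\begin{definition}
For $v\in\Z^d$, let $r_v=w_0^{n}p_0^v$ with $n=\max_i|v_i|$. We put $G(v)=G_x(w_0,r_v)$, and we call $\Gamma(v)$ the one-vertex labelled graph which defines this group.
\end{definition}

The graph $\Gamma(v)$ is standard, since $a$ and $b$ are independent.

\subsection{Isomorphisms}

\begin{lemma}\label{isos}
\begin{enumerate}
\item Up to isomorphism, $G_x(w,r)$ only depends on the classes of $w$ and $r$ for $\equiv_x$, and $G_x(w,r)\simeq G_x(w,rw)$. The same holds with $y$ in place of $x$.
\item If $rr'$ is a power of $w$, then $G_x(w,r)\simeq G_y(w,r')$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m\equiv_xn$, then $a^m$ and $a^n$ are conjugate in $H$. To change $w$ or $r$ within its class, it is thus enough to multiply $t$ or $s$ on the left by an element of $H$. To change $r$ into $rw$, we replace $s$ by $ts$.

Now assume that $rr'=w^n$. The formulas
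$$\tau=s^{-1}ts,\quad \sigma=s^{-1}t^n\qquad\text{and}\qquad t=\sigma^{-1}\tau\sigma,\quad s=\sigma^{-1}\tau^n$$
define mutually inverse isomorphisms between the free groups on $t,s$ and on $\tau,\sigma$. In $G_x(w,r)$ we have
$$\tau b\tau^{-1}=s^{-1}a^{rw}s=b^w\qquad\text{and}\qquad\sigma a\sigma^{-1}=s^{-1}a^{rr'}s=b^{r'}.$$
So the relations of $G_y(w,r')$ follow from those of $G_x(w,r)$. The formulas are symmetric, so the converse holds too.
\end{proof}

\begin{proposition}\label{sufficient}
If $v'\in\Lambda v$, then $G(v)\simeq G(v')$.
\end{proposition}

\begin{proof}
We may assume that $v'=M_jv$. For $n$ large, Lemmas \ref{cong} and \ref{isos} give
\begin{align*}
G(v)&\simeq G_x(w_0,w_0^np_0^v)\simeq G_x(w_j,w_j^np_j^v)\simeq G_y(w_j,w_j^np_j^{-v})\\
&\simeq G_y(w_0,w_0^np_0^{-M_jv})\simeq G_x(w_0,w_0^np_0^{M_jv})\simeq G(M_jv).\qedhere
\end{align*}
\end{proof}

\subsection{Invariance of the orbit}

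For the converse, we exhibit a family of labelled graphs which contains $\Gamma(v)$ and is closed under the moves.

A \textit{core} is a finite set of loops $(x^m,x^n)$ and $(y^m,y^n)$ at the vertex $\langle x,y\rangle$, with $m,n\in\mathcal N\setminus\{1\}$, such that the pairs $(m,n)$ of the first kind generate $\equiv_x$ and those of the second kind generate $\equiv_y$.

\begin{definition}\label{adm}
A labelled graph is \emph{admissible} if it consists of the vertex $\langle x,y\rangle$, a core, and one of the following sets of edges. Here $w\in W$ and $p,q,r\in\mathcal N$. In the last three cases there is a second vertex $\langle z\rangle$, which is cyclic.
$$\begin{array}{llll}
\text{Type}&\text{Edges}&\text{Condition}&\text{Value}\\ \hline
\mathrm{I}_x&(a,a^w),\ (b,a^r)&&\theta_x(r)\\
\mathrm{I}_y&(b,b^w),\ (a,b^r)&&-\theta_y(r)\\
\mathrm{II}_x&(z,z^w),\ (a,z^p),\ (b,a^r)&p\text{ is a $w$-unit}&\theta_x(r)\\
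\mathrm{II}_y&(z,z^w),\ (b,z^q),\ (a,b^r)&q\text{ is a $w$-unit}&-\theta_y(r)\\
\mathrm{III}&(z,z^w),\ (a,z^p),\ (b,z^q)&p\text{ is a $w$-unit,}&\theta_x(q/p)\\
&&\text{or $q$ is a $w$-unit}&\theta_y(q/p)
\end{array}$$
The \emph{orbit} of an admissible graph is the $\Lambda$-orbit of its value.
\end{definition}

In type III there are two values when $p$ and $q$ are both $w$-units. They have the same orbit by (\ref{unit}). The graph $\Gamma(v)$ is admissible of type $\mathrm I_x$, with value $v$.

\begin{lemma}\label{closed}
Let $\Gamma$ be a reduced admissible graph whose orbit is contained in $2\Z^d\setminus\{0\}$. Let $\Gamma'$ be a reduced graph obtained from $\Gamma$ by one move. Then $\Gamma'$ is admissible and has the same orbit as $\Gamma$.
\end{lemma}

\begin{proof}
We first note that in types I and II, the integer $r$ does not divide $w$. Otherwise all the coordinates of $\theta_x(r)$ would lie in $\{-1,0,1\}$, whereas by (\ref{unit}) one of the vectors $\pm\theta_x(r)$ would belong to the orbit of $\Gamma$. In particular $r\neq 1$.

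\begin{enumerate}
\item Assume that the move is a slide of a loop of the core.

At the vertex $\langle x,y\rangle$, the labels of the other edges are powers of $x^2$ or of $y^3$, whereas the exponents in the core are prime to $6$. So the slide is along another loop of the core. It does not change the congruences generated, and by Lemma \ref{cong} it does not create an exponent $1$. We obtain a new core, and the value is unchanged.

\item Assume that the move is a slide of one of the edges in the table.

The ends which are written $a$ and $b$ in the table cannot slide. Indeed, no exponent in the core divides $2$ or $3$, and $r\neq1$. We have seen in Section \ref{prelim} that the ends of $(z,z^w)$ do not slide. We examine the remaining ends. Types $\mathrm I_y$ and $\mathrm{II}_y$ are symmetric to types $\mathrm I_x$ and $\mathrm{II}_x$.

\textit{Type $\mathrm I_x$.} The end $a^w$ cannot slide along $(b,a^r)$, since $r$ does not divide $w$. If it slides along the core, then $w$ is replaced by a congruent integer, which lies in $W$ by Lemma \ref{cong}. If the end $a^r$ slides along the core, then $r$ is replaced by a congruent integer. If it slides along $(a,a^w)$, then $r$ is multiplied by $w^{\pm1}$. In each case the type and the value are unchanged.

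\textit{Type $\mathrm{II}_x$.} The end $z^p$ may slide along $(z,z^w)$, and $p$ remains a $w$-unit. The end $a^r$ may slide along the core, which preserves $\theta_x(r)$. It may also slide along $(a,z^p)$. We then obtain a graph of type III with $q=pr$, in which $p$ is a $w$-unit. Its value is $\theta_x(q/p)=\theta_x(r)$.

\textit{Type $\mathrm{III}$.} A slide along $(z,z^w)$ multiplies $p$ or $q$ by $w^{\pm1}$, and preserves both the condition and the value. Suppose that the end $z^q$ slides along $(a,z^p)$. Then $p$ divides $q$. One of these two integers is a $w$-unit, so $p$ is one, and $\theta_x(q/p)$ is a value of $\Gamma$. The new graph has type $\mathrm{II}_x$ with $r=q/p$, so it has this same value. In the same way, a slide of $z^p$ along $(b,z^q)$ gives a graph of type $\mathrm{II}_y$ with value $-\theta_y(p/q)=\theta_y(q/p)$.

\item Assume that the move is an induction.

It takes place at $\langle z\rangle$. It multiplies those of the exponents $p,q$ which are present by one and the same $w$-unit. The condition and the value are unchanged.

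\item Assume that the move is an $\mathcal A^{\pm1}$-move.

By Lemma \ref{cong}, in a loop of the core neither exponent is a proper divisor of the other. The two labels of a loop $(b,a^r)$ or $(a,b^r)$ are independent. So an $\mathcal A$-move can only be performed on $(a,a^w)$ in type $\mathrm I_x$, or on $(b,b^w)$ in type $\mathrm I_y$. It gives a graph of type $\mathrm{II}_x$ or $\mathrm{II}_y$ respectively, with the same $w$ and $r$.

An $\mathcal A^{-1}$-move requires a cyclic vertex of valence $3$. It thus takes a graph of type $\mathrm{II}_x$ or $\mathrm{II}_y$ to a graph of type $\mathrm I_x$ or $\mathrm I_y$ respectively, with the same $w$ and $r$.\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{necessary}
Let $v,v'\in2\Z^d\setminus\{0\}$. If $G(v)\simeq G(v')$, then $v'\in\Lambda v$.
\end{proposition}

\begin{proof}
The orbit $\Lambda v$ is contained in $2\Z^d\setminus\{0\}$. By Lemma \ref{elliptic}, Theorem \ref{CF} and Lemma \ref{closed}, the labelled graph $\Gamma(v')$ is isomorphic to an admissible graph $\Gamma$ with orbit $\Lambda v$. Since $\Gamma$ has one vertex, it has type $\mathrm I_x$ or $\mathrm I_y$.

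Call \textit{exponent} of a label its index in the maximal cyclic subgroup containing it. Exponents are preserved by isomorphisms of labelled graphs. In $\Gamma(v')$, three ends have an even exponent, whereas in type $\mathrm I_y$ only one has. So $\Gamma$ has type $\mathrm I_x$. In this type exactly one edge has an end with exponent $3$, and its other end has exponent $2r$. Hence the value of $\Gamma$ is $\theta_x(r_{v'})=v'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbits}]
Let $\Lambda$ be any finitely generated subgroup of $GL_n(\Z)$, and put $d=n+1$. Identify $\Z^n$ with the subgroup of $\Z^d$ formed by the vectors whose coordinates have sum $0$. Then $\Z^d=\Z^n\oplus\Z e_d$. We extend the action of $\Lambda$ to $\Z^d$ by fixing $e_d$. This action preserves the sum of the coordinates, so the columns of its matrices have sum $1$, and the construction applies.

The map $u\mapsto 2(u+e_d)$ is injective and $\Lambda$-equivariant, with values in $2\Z^d\setminus\{0\}$. We take
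$$K=\langle H,t\mid tat^{-1}=a^{w_0}\rangle\qquad\text{and}\qquad r(u)=r_{2(u+e_d)}.$$
Then $G_{r(u)}=G(2(u+e_d))$, and the theorem follows from Propositions \ref{sufficient} and \ref{necessary}.
\end{proof}

The graph $\Gamma(v)$ has exactly two mobile edges. Indeed $a$ is mobile, and so are the two edges outside the core. On the other hand, the conjugates in $\langle x,y\rangle$ of a label $x^m$ of the core are the $x^n$ with $n\equiv_xm$. By Lemma \ref{cong}, none of them is a proper power of $x^m$. The same holds for the labels $y^m$.

\section{The case of at most one mobile edge}\label{secdec}

Let $\Gamma$ be a standard graph with fundamental group $G$. Let $\mathcal Z$ be the finite set of primitive elements of the vertex groups which have a label among their positive or negative powers. To \textit{cross} an edge $(g,g')$ is to replace an element $g^n$ by $g'^n$, or conversely. By Bass-Serre theory, two non-trivial elements of vertex groups are conjugate in $G$ if and only if they are related by a sequence of crossings.

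\begin{lemma}\label{finite}
Let $g$ be a label of $\Gamma$, and let $C(g)$ be the set of elements of the vertex groups which are conjugate to $g$. Then $g$ is mobile if and only if $C(g)$ is infinite. One can decide whether $g$ is mobile.
\end{lemma}

\begin{proof}
If $g$ is mobile then $C(g)$ is infinite. Every element of $C(g)$ has the form $z^m$, where $z\in\mathcal Z$ and $m\geq 1$ is a product of primes which divide exponents of labels. If $C(g)$ is infinite, Dickson's lemma gives two elements $z^m$ and $z^{m'}$ of $C(g)$ with $m$ a proper divisor of $m'$. Then $z^m$ is mobile, and so is $g$. To decide mobility, we enumerate $C(g)$ until either it is exhausted or such a pair appears.
\end{proof}

The \textit{slide class} of $\Gamma$ is the set of labelled graphs, reduced or not, obtained from $\Gamma$ by slides. They all have the same vertex groups and the same number of mobile edges.

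\begin{proposition}\label{slides}
Assume that $\Gamma$ has at most one mobile edge. A standard graph $\Gamma'$ has fundamental group isomorphic to $G$ if and only if it is isomorphic to a graph in the slide class of $\Gamma$.
\end{proposition}

\begin{proof}
The condition is clearly sufficient. For the converse, we follow the sequence of moves given by Lemma \ref{elliptic} and Theorem \ref{CF}.

Say that a graph is \textit{expanded} if it is obtained from a graph of the slide class by replacing a loop $(g,g^w)$, with $|w|\geq2$, by a new cyclic vertex $\langle z\rangle$, a loop $(z,z^w)$ and an edge $(g,z^\ell)$. We claim that every graph of the sequence is in the slide class or is expanded.

A graph of the slide class has no cyclic vertex $\langle z\rangle$ with a loop $(z,z^w)$ such that $|w|\geq2$. Indeed every edge at such a vertex is mobile, so the graph would consist of this single loop. This is impossible because $G$ contains $\Z^2$. Hence the only non-trivial moves on a graph of the slide class are slides and $\mathcal A$-moves, and an $\mathcal A$-move gives an expanded graph.

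In an expanded graph, the only mobile edges are $(z,z^w)$ and $(g,z^\ell)$, and no other edge slides along them. The possible moves are therefore the following.
\begin{itemize}
\item A non-mobile edge slides along another one. This slide can be performed before expanding.
\item The end $g$ of $(g,z^\ell)$ slides along a non-mobile edge. This amounts to sliding both ends of $(g,g^w)$ before expanding.
\item The end $z^\ell$ slides along $(z,z^w)$, or there is an induction at $\langle z\rangle$. This only changes $\ell$.
\item An $\mathcal A^{-1}$-move removes $\langle z\rangle$, and we are back in the slide class.
\end{itemize}
This proves the claim. An expanded graph has a cyclic vertex $\langle z\rangle$ without a loop $(z,z)$, so it is not standard. Thus the last graph of the sequence is in the slide class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
If one of the graphs has no edge, the problem is trivial. Otherwise let $\Gamma$ and $\Gamma'$ be standard graphs of the two groups, where $\Gamma$ has at most one mobile edge. By Lemma \ref{finite} we can find this edge $e$, if it exists. We have to test the condition of Proposition \ref{slides}.

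Let $\sim$ be the equivalence relation generated by crossing the non-mobile edges of $\Gamma$, on the set of elements $z^m$ with $z\in\mathcal Z$ and $m\geq1$. This relation is decidable. To see this, encode $z^m$ as the formal product of the symbol $z$ and of the prime factors of $m$. An edge $(g,g')$ gives two relations, one between the encodings of $g$ and $g'$ and one between those of their inverses. Each instance of $\sim$ then becomes an instance of the word problem in a finitely presented commutative monoid, and this problem is uniformly decidable \cite{MaMe}.

The non-mobile edges only slide along each other, and these slides do not change $\sim$. Each of their labels stays in a finite set $C(g)$. So these edges have finitely many possible positions, and we can compute the list $\mathcal L$ of these positions. A graph of the slide class is given by an element of $\mathcal L$, together with an arbitrary replacement of each label of $e$ by a $\sim$-equivalent element.

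An isomorphism from $\Gamma'$ to a graph of the slide class sends the primitive roots of the labels of $\Gamma'$ into $\mathcal Z$. There are finitely many ways to match the vertices and the oriented edges, to choose the signs of the edges, and to send these roots into $\mathcal Z$. For each choice, the Hermite normal form tells us whether the map on roots extends to isomorphisms of the vertex groups. If it does, it determines the images of all the labels of $\Gamma'$. It remains to check that the images of the non-mobile edges form an element of $\mathcal L$, and that the two other labels, if any, are $\sim$-equivalent to those of $e$.
\end{proof}

\section{Undecidability}

We now choose the group $\Lambda$. The next lemma combines two known constructions. The encoding of an equivalence relation in a finitely presented group goes back to Miller \cite{Mil}, and the linear action of Mihailova's subgroup \cite{Mih} is the idea used in \cite{BMV}.

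\begin{lemma}\label{ceer}
Let $E$ be a recursively enumerable equivalence relation on $\N$. There exist a finitely generated subgroup $\Lambda$ of $GL_4(\Z)$ and a computable sequence $(u_n)$ in $\Z^4$ such that $u_m\in\Lambda u_n$ if and only if $m\mathrel{E}n$.
\end{lemma}

\begin{proof}
The group $\langle q_0,q_1,\dots\mid q_m=q_n\text{ for }m\mathrel{E}n\rangle$ is recursively presented, and it is free on the set of classes of $E$. By the embedding theorems of Higman-Neumann-Neumann and Higman \cite{HNN,Hig}, it embeds in a finitely presented group $Q$, and a word representing $q_n$ can be computed from $n$. In the free product $\widehat Q=Q*\langle h\rangle$, the elements $q_mh$ and $q_nh$ are conjugate if and only if $q_m=q_n$, that is, if and only if $m\mathrel{E}n$.

Let $F$ be the free group on the generators of a finite presentation of $\widehat Q$, and embed $F$ in $SL_2(\Z)$. Let $L\subset F\times F$ be the group of pairs whose two entries have the same image in $\widehat Q$. It is generated by the pairs $(g,g)$ with $g$ a generator and the pairs $(1,\rho)$ with $\rho$ a relator. It acts on the group $\Z^4$ of $2\times2$ integer matrices by $(f,f')\cdot X=fXf'^{-1}$. Let $\Lambda$ be its image in $GL_4(\Z)$.

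If two matrices $X,X'\in F$ are in the same orbit, their images in $\widehat Q$ are conjugate. Conversely, suppose that $X'$ and $fXf^{-1}$ have the same image for some $f\in F$. Then $(f,X'^{-1}fX)$ belongs to $L$ and sends $X$ to $X'$. We may thus take for $u_n$ the matrix of the word $q_nh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the finite presentations effectively as $P_0,P_1,\dots$. By Tietze's theorem, the relation ``$P_m$ and $P_n$ present isomorphic groups'' is recursively enumerable. Lemma \ref{ceer} gives a group $\Lambda$ and vectors $u_n$. We apply Theorem \ref{orbits} to $\Lambda$, and we put $r(P_n)=r(u_n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{undec}]
Fix a presentation $P'$ of the trivial group. Then $G_{r(P)}\simeq G_{r(P')}$ if and only if $P$ presents the trivial group. This is undecidable by the Adian-Rabin theorem \cite{Rab}.
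\end{proof}

\end{document}
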